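\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\eu}{eu}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\wh}{\widehat}

\title{Contact squeezing and non-squeezing of balls into cylinders at large scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
Eliashberg, Kim and Polterovich (2006) asked whether the prequantization in $\R^{2n}\times S^1$ of a ball of capacity $R>1$ can be squeezed into that of a ball, or of a cylinder, of capacity $r<R$ when no integer lies between $r$ and $R$. For the ball the answer is no, by work of Chiu, of Fraser, and of Fraser, Sandon and Zhang. We prove that for the cylinder, and even for the cube, the answer is yes whenever $n\geq 2$. We then extend the non-squeezing theorem from the ball to the targets $B^{2d}(R)\times\R^{2n-2d}$. For every $R$ we find the threshold in $d$ that separates squeezing from non-squeezing, up to an additive constant which is zero when $R$ is irrational or has squarefree numerator. The threshold is that of the Borsuk--Ulam problem for a finite cyclic group: a squeezing produces equivariant maps between representation spheres, and suitable equivariant maps produce a squeezing.
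\end{abstract}

\maketitle

\section{Introduction}

Let $\R^{2n}=\C^n$ carry the Liouville form $\lambda_0=\frac12\sum_j(x_jdy_j-y_jdx_j)$ and the symplectic form $\omega_0=d\lambda_0$. We measure sizes by area, so we put $\|z\|^2=\pi|z|^2$ and
\[
B^{2n}(R)=\{\|z\|^2<R\}\,,\qquad Z_d(R)=B^{2d}(R)\times\C^{n-d}\quad(1\leq d\leq n)\,.
\]
The domains $Z_d(R)$ interpolate between the cylinder $Z_1(R)$ and the ball $Z_n(R)$. Gromov's theorem \cite{Gromov} treats them all alike: for $r<R$, none of the $Z_d(r)$ contains a symplectic image of $B^{2n}(R)$.

Now let $S^1=\R/\Z$, with coordinate $\theta$, and give $\R^{2n}\times S^1$ the contact form $\alpha_0=d\theta-\lambda_0$. The prequantization of $\mathcal U\subset\R^{2n}$ is $\wh{\mathcal U}=\mathcal U\times S^1$. A \emph{contact squeezing} of a bounded domain $\mathcal V_1$ into a domain $\mathcal V_2$ is a compactly supported contact isotopy $\{\psi_s\}_{s\in[0,1]}$ of $\R^{2n}\times S^1$ with $\psi_0=\id$ and $\psi_1(\overline{\mathcal V_1})\subset\mathcal V_2$. Let $r\leq R$. Eliashberg, Kim and Polterovich \cite[Theorems 1.2 and 1.3]{EKP} showed that $\wh B^{2n}(R)$ cannot be squeezed into $\wh Z_1(r)$ if $[r,R]$ contains an integer, and that it can be squeezed into $\wh B^{2n}(r)$ if $R<1$ and $n\geq2$. For $n=1$ no squeezing is possible \cite{Eli91}. In \cite[Section 1.1]{EKP} they asked what happens when $m<r<R<m+1$ for an integer $m\geq1$, both for the ball $\wh B^{2n}(r)$ and for the cylinder $\wh Z_1(r)$ as target.

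For the ball there is no squeezing. This was proved by Chiu \cite{Chiu} with microlocal sheaves, by Fraser \cite{Fraser} with SFT, and by Fraser, Sandon and Zhang \cite{FSZ} with generating functions, following Sandon's treatment \cite{San11} of the integer case. Zhang \cite{Zhang} extended Chiu's invariants to convex toric domains. To our knowledge the question for the cylinder has remained open (compare the survey \cite[Section 3]{Ulj}). Gromov's theorem suggests that the answer should be the same as for the ball. It is the opposite.

\begin{thm}[Contact squeezing at large scale]\label{thm: cylinder}
Let $n\geq2$ and $0<r\leq R$. Let $\mathcal U$ be either $Z_d(r)$ with $d\leq n/2$, or a product $B^{2d_1}(r)\times\dots\times B^{2d_s}(r)\subset\R^{2n}$ with all $d_i\leq n/2$. Then there is a contact squeezing of $\wh B^{2n}(R)$ into $\wh{\mathcal U}$ if and only if $[r,R]$ contains no integer.
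\end{thm}

Thus the integer condition of \cite{EKP} is optimal for the cylinder, and even for the cube $B^2(r)\times\dots\times B^2(r)$. One then wants to know how far the non-squeezing theorem of \cite{Chiu,Fraser,FSZ} does extend, that is, for which $d$ it holds with $Z_d(R)$ in place of the ball. This depends on the arithmetic of $R$. For $R=k/j\geq1$ in lowest terms with $j\geq2$ we put
\[
\nu(R)=\min\Big\{\,\sum_{l=1}^{j-1}\gcd(l,q)\;\Big|\;q\text{ is a prime power dividing }k\text{ and }q>j\,\Big\}\,.
\]
We put $\nu(R)=0$ if $R$ is an integer, and $\nu(R)=\infty$ if $R$ is irrational or no such $q$ exists. For instance $\nu(3/2)=1$, $\nu(5/3)=2$, $\nu(4/3)=3$ and $\nu(6/5)=\infty$.

\begin{thm}[Contact non-squeezing at large scale, and its threshold]\label{thm: threshold}
Let $R\geq1$ and $1\leq d\leq n$.
\begin{itemize}
\item[(i)] If $d=n$ or $d>(n-d)\,\nu(R)$, then no compactly supported contactomorphism maps the closure of $\wh B^{2n}(R)$ into $\wh Z_d(R)$.
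\item[(ii)] There is a constant $c(R)\geq0$, depending only on $R$, such that for $d<n$ and $d\leq(n-d)\,\nu(R)-c(R)$ there is a contact squeezing of $\wh B^{2n}(R)$ into $\wh Z_d(R)$. For $R=k/j$ in lowest terms such a squeezing also exists whenever $d\leq(n-d)(j-1)$.
\end{itemize}
One can take $c(R)=0$ if $\nu(R)$ equals $j-1$ or $\infty$. In particular, the condition in (i) is necessary and sufficient if $R$ is irrational, if $k$ is squarefree, or if $j\leq2$.
\end{thm}

The case $d=n$ is the theorem of \cite{Chiu,Fraser,FSZ}. When $k$ has a prime factor larger than $j$, the non-existence of a squeezing in (i) can also be read off from the computations of Zhang \cite{Zhang}. To our knowledge the remaining cases of (i), such as $R=4/3$ or $R=9/8$, and all of (ii) are new. For $n/2<d\leq2n/3$ the values of $R\geq1$ that admit no squeezing are exactly the elements of $\frac12\Z$, so the bound $n/2$ in Theorem \ref{thm: cylinder} is sharp. For every $d<n$ these values form a discrete set. At $R=6/5$ the non-squeezing theorem fails as soon as one complex direction of the target is left unconstrained, however large $n$ is.

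Part (i) comes from an obstruction that holds for all ellipsoids $E(a)=\{\sum_i\|z_i\|^2/a_i<1\}$. Let $\C_l$ denote $\C$ with the generator of $\Z_k=\Z/k\Z$ acting by $e^{2\pi il/k}$, let $S(U)$ be the unit sphere of a representation $U$, and put
\[
V_k(a)=\bigoplus_{i=1}^n\;\bigoplus_{0<l<k/a_i}\C_l\,,\qquad
W_k(b)=\bigoplus_{i=1}^n\;\bigoplus_{0<l\leq k/b_i}\C_l\,.
\]

\begin{thm}\label{thm: obstruction}
Suppose that there is a contact squeezing of $\wh E(a)$ into $\wh E(b)$. Then for every $k\geq1$ there are a finite dimensional complex representation $T$ of $\Z_k$ and an equivariant map
\[
S\big(W_k(b)\oplus T\big)\longrightarrow S\big(V_k(a)\oplus T\big)
\]
whose restriction to $S(T)$ is equivariantly homotopic to the inclusion. Consequently, in $\Z[x]/(x^k-1)$,
\begin{equation}\label{eq: divisibility}
\prod_{i=1}^n\prod_{0<l\leq k/b_i}(1-x^l)\quad\text{divides}\quad\prod_{i=1}^n\prod_{0<l<k/a_i}(1-x^l)\,.
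\end{equation}
\end{thm}

The case $d=n$ of Theorem \ref{thm: threshold} follows quickly. A squeezing of $\wh B^{2n}(R)$ into itself also squeezes $\wh B^{2n}(R')$ into itself for all $R'$ close to $R$, so we may assume that $R=k/j$ with $k$ prime and $j<k$. Evaluating \eqref{eq: divisibility} at $\xi=e^{2\pi i/k}$ and cancelling common factors shows that $1-\xi^j$ is a unit of $\Z[\xi]$. This is absurd, since its norm is $k$. The passage from isotopies to arbitrary contactomorphisms is Lemma \ref{lemma: coarse}.

The proof of Theorem \ref{thm: obstruction} uses only finite dimensional approximations of the action functional, in the tradition of Conley--Zehnder \cite{CZ} and Ekeland--Hofer \cite{EH}, and equivariant Bott periodicity. The use of a cyclic symmetry goes back to \cite{Chiu}, and finite covers of $\R^{2n}\times S^1$ play a central role in \cite{Fraser}. Our twisted orbits are the counterpart of the translated chains of \cite{FSZ}, and the idea of following the sublevel set at zero of a homogeneous function is Givental's \cite{Givental}. Applying $K$-theory to maps between representation spheres is classical, see \cite{Bartsch90,Crabb}. Equivariant invariants of symplectic domains with coefficients in complex-oriented ring spectra have recently been developed by Li and Zhang \cite{LZ}.

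The squeezings are elementary. For Theorem \ref{thm: cylinder} we use a fractional version of the twisting map of \cite[Proposition 1.24]{EKP}. It turns the problem into a $\Z_{m+1}$-equivariant problem in $\C^n$, which is solved by a translation in suitable coordinates. For Theorem \ref{thm: threshold}(ii) we use an equivariant map of spheres to push the ball off the boundary of the target. The maps needed to reach $\nu(R)$ when $j-1<\nu(R)<\infty$ are due to Stolz \cite{Stolz}, Meyer \cite{Meyer} and Crabb \cite{Crabb}.

\begin{rmk}
Two points are not settled here. We do not determine the exact threshold within the window of width $c(R)$. Moreover, for $n/2<d<n$, Theorem \ref{thm: threshold}(ii) gives a squeezing of $\wh B^{2n}(R)$ into $\wh Z_d(r)$ only for $r$ close to $R$. We do not know whether one exists whenever $[r,R]$ avoids all the values at which squeezing is impossible.
\end{rmk}

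Section \ref{sec: prelim} contains preliminaries, and Theorem \ref{thm: cylinder} is proved in Section \ref{sec: cylinder}. In Section \ref{sec: functions} we introduce the $\Z_k$-invariant functions from which Theorem \ref{thm: obstruction} is derived in Section \ref{sec: obstruction}. In Section \ref{sec: local} we construct squeezings from equivariant maps, and the calculations of Section \ref{sec: balls} complete the proof of Theorem \ref{thm: threshold}.

\section{Contact isotopies and homogeneous Hamiltonians}\label{sec: prelim}

We write $\langle z,z'\rangle=\pi\sum_iz_i\overline{z_i'}$. The symplectization of $\R^{2n}\times S^1$ is $M=\C^n\times S^1\times\R_{>0}$, with coordinates $(z,\theta,\eta)$, symplectic form $\Omega=d(\lambda_0-\eta\,d\theta)$ and projection $(z,\theta,\eta)\mapsto(z/\sqrt\eta,\theta)$. With the convention $\iota_{X_G}\Omega=dG$, Hamilton's equations are
\[
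\dot z=-2i\,\partial G/\partial\bar z\,,\qquad\dot\theta=\partial G/\partial\eta\,,\qquad\dot\eta=-\partial G/\partial\theta\,.
\]
A function on $M$ is \emph{homogeneous} if $G(\sqrt c\,z,\theta,c\eta)=c\,G(z,\theta,\eta)$ for all $c>0$. Compactly supported contact isotopies correspond to the flows of time-dependent homogeneous functions that vanish on $\{\eta\leq c\|z\|^2\}$ for some $c>0$. If $Q_a(z)=\sum_i\|z_i\|^2/a_i$, then the preimage of $\wh E(a)$ in $M$ is $\{\eta>Q_a\}$.

A compactly supported Hamiltonian isotopy $\{\varphi_s\}$ of $\C^n$ lifts to the isotopy
\begin{equation}\label{eq: lift}
(z,\theta)\mapsto\big(\varphi_s(z),\theta+S_s(z)\big)
\end{equation}
of $\C^n\times\R$ or $\C^n\times S^1$, where $S_s$ is the compactly supported primitive of $\varphi_s^*\lambda_0-\lambda_0$. The lift preserves $\alpha_0$.

In \cite{Fraser,FSZ} a compactly supported contactomorphism that maps $\overline{\mathcal V_1}$ into $\mathcal V_2$ is called a \emph{coarse} squeezing, and in \cite{FSZ,Ulj} it is left open whether this notion is weaker than squeezing. The usual commutator trick shows that it is not.

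\begin{lemma}\label{lemma: coarse}
Let $\psi$ be a compactly supported contactomorphism of $\R^{2n}\times S^1$ and let $K$ be a compact set. Then $\psi$ agrees on $K$ with the time-1 map of a compactly supported contact isotopy.
\end{lemma}

\begin{proof}
Take a ball $B\subset\R^{2n}$ such that $\wh B$ contains $K$ and the support of $\psi$. Let $\{\rho_s\}$ be the lift of a compactly supported Hamiltonian isotopy whose time-1 map displaces $B$. The compactly supported contact isotopy $\psi\rho_s\psi^{-1}\rho_s^{-1}$ starts at the identity. Since $\rho_1^{-1}(K)$ misses the support of $\psi$, its time-1 map equals $\psi$ on $K$.
\end{proof}

\section{$\Z_k$-equivariant Hamiltonian isotopies squeezing balls into cylinders}\label{sec: cylinder}

In this section $m\geq1$ is an integer and $k=m+1$. The group $\Z_k$ acts on all complex vector spaces by multiplication by $k$-th roots of unity.

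\begin{lemma}\label{lemma: push}
Let $g\geq2$, $r>m$ and $\delta>0$. There is a $\Z_k$-invariant Hamiltonian on $\C^g$ with complete flow $\{\varphi_t\}$ such that, for every compact set $K$ and all large $t$, the points $Z$ of $\varphi_t(K)$ satisfy
\begin{equation}\label{eq: push}
\|Z_i\|^2\leq\frac rk\,\|Z\|^2+\delta\qquad\text{for }i=1,\dots,g\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $I_i=\|Z_i\|^2-m\sum_{l\neq i}\|Z_l\|^2$. Since $m\geq1$, the open sets $\mathcal O_i=\{I_i>0\}$ are pairwise disjoint. On $\mathcal O_i$ write $Z_i=|Z_i|e^{2\pi i\phi}$, and let $\zeta\in\C^{g-1}$ be the vector of the other coordinates multiplied by $e^{2\pi im\phi}$. Then $(I_i,\phi,\zeta)$ identifies $\mathcal O_i$ with $\R_{>0}\times S^1\times\C^{g-1}$, and
\[
\lambda_0=\|Z_i\|^2d\phi+\lambda_0(\zeta)-m\|\zeta\|^2d\phi=I_i\,d\phi+\lambda_0(\zeta)\,.
\]
The generator of $\Z_k$ multiplies $\zeta$ by $e^{2\pi i(m+1)/k}=1$, so $\zeta$ is $\Z_k$-invariant.

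Take a smooth function $\chi$ equal to $0$ on $(-\infty,\delta/2]$ and to $1$ on $[\delta,\infty)$. Let $G=\chi(I_i)\Im\zeta_1$ on each $\mathcal O_i$, and $G=0$ elsewhere. This is a smooth invariant function. On $\mathcal O_i$ its flow preserves $I_i$, adds $t\chi(I_i)$ to $\zeta_1$, and rotates $\phi$ at a constant speed along each trajectory. Hence the flow is complete and preserves each $\mathcal O_i$ and each set $\{I_i\leq\delta\}$. Now
\[
k\|Z_i\|^2-r\|Z\|^2=I_i-(r-m)\|Z\|^2\,.
\]
So the $i$-th inequality holds on $\{I_i\leq\delta\}$. On the image of $K\cap\{I_i\geq\delta\}$ the function $I_i$ stays bounded, while $\|Z\|\geq\|\zeta\|$ tends uniformly to infinity with $t$. The inequality thus holds there too for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cylinder}]
Since $\mathcal U\subset Z_1(r)$, an integer in $[r,R]$ excludes a squeezing by \cite[Theorem 1.2]{EKP}, or by Theorem \ref{thm: threshold}(i). Since $B^{2n}(r)\subset\mathcal U$, the case $R<1$ follows from \cite[Theorem 1.3]{EKP}. It remains to treat $m<r\leq R<k$. As $Z_d(r)$ contains $B^{2d}(r)\times B^2(r)\times\dots\times B^2(r)$, we may assume that $\mathcal U$ is a product of balls.

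Consider the map
\[
F:\C^n\times\R\to\wh B^{2n}(k)\,,\qquad F(Z,\theta)=\Big(\frac{e^{2\pi i\theta/k}\,Z}{\sqrt{1+\|Z\|^2/k}}\,,\;\theta\Big)\,.
\]
It is a covering, with deck group generated by $(Z,\theta)\mapsto(e^{-2\pi i/k}Z,\theta+1)$. From $\lambda_0(e^{2\pi i\theta/k}Z)=\lambda_0(Z)+\|Z\|^2d\theta/k$ we get
\[
F^*\alpha_0=\frac{d\theta-\lambda_0}{1+\|Z\|^2/k}\,.
\]
If $\{\varphi_s\}$ is generated by a compactly supported $\Z_k$-invariant Hamiltonian, then the functions $S_s$ are invariant and the lift \eqref{eq: lift} commutes with the deck group. It therefore descends to a compactly supported contact isotopy of $\wh B^{2n}(k)$, which we extend by the identity.

The preimage under $F$ of the closure of $\wh B^{2n}(R)$ is $K\times\R$ for a closed ball $K$. So it suffices to find such an isotopy for which all $Z\in\varphi_1(K)$ satisfy
\begin{equation}\label{eq: goal}
\sum_{i\in A}\|Z_i\|^2<r+\frac rk\,\|Z\|^2
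\end{equation}
whenever $A\subset\{1,\dots,n\}$ is the set of indices of a factor of $\mathcal U$.

Let $d=\max d_i$, and divide the coordinates into $d$ groups according to their index modulo $d$. Each group has at least two elements, since $d\leq n/2$. Each set $A$ consists of at most $d$ consecutive indices, so it meets each group at most once. Apply Lemma \ref{lemma: push} with $\delta=r/2n$ in every group, and run the product of the resulting flows for a long time. Summing \eqref{eq: push} over $i\in A$ gives \eqref{eq: goal}. Finally, rescale time and multiply the Hamiltonian by a radial cut-off function equal to $1$ near the trajectories of $K$.
\end{proof}

\section{$\Z_k$-invariant functions detecting twisted orbits}\label{sec: functions}

Fix integers $k,N\geq1$. We write the points of $\C^{n+1}$ as $u=(z,w)$ with $w\in\C$, and put $\tau(z,w)=(z,e^{-2\pi i/N}w)$. The formula
\begin{equation}\label{eq: cover}
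w=\sqrt{N\eta/\pi}\;e^{-2\pi i\theta/N}
\end{equation}
identifies the $N$-fold cover of $(M,\Omega)$ with $(\{w\neq0\},\omega_0)$, and $\tau$ generates the deck group.

We call $H:\C^{n+1}\to\R$ \emph{admissible} if it is smooth away from the origin, $\tau$-invariant, and satisfies $H(cu)=c^2H(u)$ for $c>0$. Such a function is $\mathcal C^1$, and $|X_H(u)|\leq C|u|$ for some constant $C$. A family of admissible functions is called smooth if it is smooth away from the origin. A \emph{twisted orbit} of $H$ is a non-zero solution $u:\R\to\C^{n+1}$ of $\dot u=X_H(u)$ with $u(t+k)=\tau^ku(t)$.

Let $\mathcal E_L$ be the space of paths $u=(z,w)$ of the form
\[
z(t)=\sum_{|l|\leq L}z_l\,e^{-2\pi ilt/k}\,,\qquad w(t)=\sum_{|l|\leq L}w_l\,e^{-2\pi i(1/N+l/k)t}\,,
\]
where $z_l=(z_{l,1},\dots,z_{l,n})\in\C^n$ and $w_l\in\C$, with the $L^2$ inner product on $[0,k]$. Denote by $\av$ the average over $[0,k]$, and define $\A_H:\mathcal E_L\to\R$ by
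\[
\A_H(u)=\av H(u)-\sum_l\frac lk\,\|z_l\|^2-\sum_l\Big(\frac1N+\frac lk\Big)\|w_l\|^2\,.
\]
This function is $\mathcal C^1$ and homogeneous of degree two. Its critical points are the solutions of $\dot u=\Pi_LX_H(u)$, where $\Pi_L$ is the orthogonal projection to $\mathcal E_L$. It is invariant under the $\Z_k$-action generated by $u(t)\mapsto\tau^{-1}u(t+1)$, which multiplies $z_l$ and $w_l$ by $e^{-2\pi il/k}$. We put
\[
\N(H)=\{\,u\in S(\mathcal E_L)\mid\A_H(u)<0\,\}\,.
\]
Clearly $H\leq H'$ implies $\N(H')\subset\N(H)$.

\begin{prop}\label{prop: continuation}
Let $\{H^s\}_{s\in[0,1]}$ be a smooth family of admissible functions without twisted orbits. For all large $L$ there is an equivariant map $\N(H^0)\to\N(H^1)$ with the following property: its restriction to any invariant set contained in all the $\N(H^s)$ is equivariantly homotopic, in $\N(H^1)$, to the inclusion.
\end{prop}

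\begin{proof}
We first show that for large $L$ no $\A_{H^s}$ has a non-zero critical point. Otherwise, for a sequence $L\to\infty$ we find $s_L$ and $u_L\in S(\mathcal E_L)$ with $\dot u_L=\Pi_LX_{H^{s_L}}(u_L)$. The derivatives $\dot u_L$ are bounded in $L^2$. Along a subsequence we thus have $s_L\to s$ and $u_L\to u\neq0$ uniformly. The right hand sides then converge in $L^2$ to $X_{H^s}(u)$, so $u$ is a twisted orbit of $H^s$, a contradiction.

Fix such an $L$. The function $f(s,u)=\A_{H^s}(u)$ is $\mathcal C^1$ on $[0,1]\times S(\mathcal E_L)$. At a zero of $f$ the radial derivative of $\A_{H^s}$ vanishes by homogeneity, so the gradient of $f(s,\cdot)$ on the sphere is non-zero. Approximate this gradient by a smooth vector field, average over $\Z_k$, and multiply by a large negative constant. We obtain a smooth equivariant time-dependent vector field $Y_s$ such that $\partial_sf+d_uf(Y_s)<0$ on the compact set $\{f=0\}$. Hence the flow $\Theta_s$ of this field from time $s$ to time $1$ maps $\N(H^s)$ into $\N(H^1)$. The required map is $\Theta_0$, and the homotopy is $\{\Theta_s\}$.
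\end{proof}

\section{$\Z_k$-equivariant maps induced by a contact squeezing}\label{sec: obstruction}

In this section we prove Theorem \ref{thm: obstruction}. Fix $k$ and a contact squeezing of $\wh E(a)$ into $\wh E(b)$, with lift $\{\Psi_s\}$ to $M$. By compactness we may slightly increase the $a_i$ and slightly decrease the $b_i$. This does not change $V=V_k(a)$ or $W=W_k(b)$, and allows us to assume that none of the numbers $k/a_i$, $k/b_i$ is an integer. We write $Q=Q_b$ and $x_+=\max(x,0)$.

Choose $\mu\in(1,2)$ such that no interval $[k/a_i,\mu k/a_i]$ contains an integer, and define
\[
H_0=\mu(\eta-Q_a)\,,\qquad H_s=H_0\circ\Psi_s^{-1}\,.
\]
These homogeneous functions all coincide on a set $\{\eta\leq c\|z\|^2\}$, so they extend to $\eta=0$. The squeezing condition says that $H_1<0$ on $\{\eta\leq Q\}$, where from now on we omit the points with $(z,\eta)=(0,0)$. The slice $\{\eta+Q=1,\ \eta\geq0\}$ is compact. So we can choose $\delta\in(0,1/2)$ such that $H_1+\delta Q<0$ on $\{\eta\leq Q\}$ and, for all $i$,
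\begin{equation}\label{eq: delta}
k\delta<b_i\,,\qquad\big[(1-2\delta)k/b_i\,,\,(1+2\delta)k/b_i\big]\cap\Z=\emptyset\,.
\end{equation}
Again by compactness, there is $\Lambda_1\geq3$ with
\begin{equation}\label{eq: Lambda}
H_1\leq\Lambda_1(\eta-Q)_+-\delta Q\,,\qquad H_s\leq\Lambda_1\eta-\delta Q\quad\text{for all }s\,.
\end{equation}

Let $\beta$ be a smooth convex function with $\beta(v)=0$ for $v\leq1-\delta$ and $\beta(v)=v-1$ for $v\geq1+\delta$. For $v\geq0$ we have $(v-1)_+\leq\beta(v)\leq(v-1)_++\delta$ and $\beta(v)\leq v$. For $1<\Lambda\leq\Lambda_1$ put
\[
K_\Lambda=\Lambda\,Q\,\beta(\eta/Q)-\delta Q\,,
\]
which equals $\Lambda(\eta-Q)-\delta Q$ near $z=0$ and $-\delta Q$ near $\eta=0$. Then
\begin{equation}\label{eq: K}
H_1\leq K_{\Lambda_1}\,,\qquad K_\Lambda\leq\Lambda\eta-\delta Q\,,\qquad K_\Lambda\leq\Lambda\eta-Q+2(Q-\eta)_+\ \text{ if }\Lambda\leq2\,.
\end{equation}
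The last inequality uses $(\eta-Q)_+=\eta-Q+(Q-\eta)_+$ and $\Lambda(1-\delta)+\delta\geq1$.

Fix $N>k\Lambda_1$. Through \eqref{eq: cover} the families $H_s$ and $K_\Lambda$ become smooth families of admissible functions on $\C^{n+1}$, with $\eta=\|w\|^2/N$.

\begin{lemma}\label{lemma: no orbits}
The functions $H_s$ and $K_\Lambda$ have no twisted orbits.
\end{lemma}

\begin{proof}
Let $H$ be $H_0$ or $K_\Lambda$. It depends only on $\eta$ and the $\|z_i\|^2$. Its flow therefore multiplies $w$ and $z_i$ by $e^{-2\pi i\omega t}$, where the frequency $\omega$ is $\partial_\eta H/N$ and $\partial H/\partial\|z_i\|^2$ respectively. On a twisted orbit with $z_i\neq0$ the frequency of $z_i$ lies in $\frac1k\Z$. On a twisted orbit with $w\neq0$ we have $k(\partial_\eta H-1)/N\in\Z$. This forces $\partial_\eta H=1$, because $0\leq\partial_\eta H\leq\Lambda_1<N/k$.

For $H_0$ we have $\partial_\eta H_0=\mu\neq1$ and $k\mu/a_i\notin\Z$, so there is no twisted orbit. The Hamiltonian of $\{\Psi_s\}$ vanishes near $\eta=0$, so it lifts to an admissible one. The flow of the lift commutes with $\tau$ and carries $H_0$ to $H_s$. Hence $H_s$ has no twisted orbit either.

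Consider a twisted orbit of $K_\Lambda$. If $w=0$, then $z_i$ has frequency $-\delta/b_i$, which is excluded by \eqref{eq: delta}. If $w\neq0$, then $\partial_\eta K_\Lambda=1$. As $\Lambda>1$, this means that $z\neq0$ and that $v=\eta/Q$ satisfies $\Lambda\beta'(v)=1$ and $|v-1|<\delta$. By convexity, $0\leq\Lambda\beta(v)\leq\Lambda\beta'(v)(v-1+\delta)\leq2\delta$. So
\[
\partial K_\Lambda/\partial Q=\Lambda\beta(v)-v-\delta\in[-1-2\delta,-1+2\delta]\,.
\]
The frequency of $z_i$ is this number divided by $b_i$, which is again excluded by \eqref{eq: delta}.
\end{proof}

From now on $L$ is larger than all the $k/a_i$ and $k/b_i$. Let $T\subset\mathcal E_L$ be spanned by the modes $z_l$ with $l\geq0$ and $w_l$ with $l\geq1$. We identify $V$ with the span of the modes $z_{-l,i}$ for $0<l<k/a_i$, and $W$ with the span of the modes $z_{-l,i}$ for $0<l<k/b_i$. These identifications are equivariant.

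Suppose that $H\leq\Lambda\eta-\delta Q$ with $1<\Lambda\leq\Lambda_1$, and that $u$ lies in the sum of $T$ and the mode $w_0$. Then
\begin{equation}\label{eq: on T}
\A_H(u)\leq\frac{\Lambda-1}N\,\|w_0\|^2-\delta\av Q(z)-\Big(\frac1k-\frac{\Lambda-1}N\Big)\sum_{l\geq1}\|w_l\|^2\,.
\end{equation}
In particular, by \eqref{eq: Lambda} and \eqref{eq: K}, the sphere $S(T)$ is contained in all the sets $\N(H_s)$ and $\N(K_\Lambda)$.

\begin{lemma}\label{lemma: test}
There is $\epsilon\in(0,1)$, independent of $L$, for which there is an equivariant map $S(W\oplus T)\to\N(K_{1+\epsilon})$ whose restriction to $S(T)$ is equivariantly homotopic to the inclusion.
\end{lemma}

\begin{proof}
Let $(z,w^+)\in W\oplus T$, and put $|z|_2^2=\sum_l\|z_l\|^2$. By the definition of $W$,
\[
D(z):=\sum_{l,i}\Big(\frac1{b_i}+\frac lk\Big)\|z_{l,i}\|^2\geq\gamma\,|z|_2^2
\]
for some $\gamma>0$ independent of $L$. Write $z=z'+z''$, where $z''$ consists of the modes with $l>8k/\min b_i$. Then $4\av Q(z'')\leq D(z)/2$. Since $z'$ involves a bounded number of modes, there is $C$ independent of $L$ with $2Q(z'(t))\leq C|z|_2^2$ for all $t$.

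Let $J(z,w^+)\in\mathcal E_L$ be obtained from $(z,w^+)$ by adding the mode $w_0\in\R_{\geq0}$ with $\|w_0\|^2=2NC|z|_2^2$. The map $J$ is continuous, and it is equivariant because $\Z_k$ fixes $w_0$. Along the path $J(z,w^+)$ we have
\[
\eta\geq\frac{\|w_0\|^2}{2N}-\frac{\|w^+\|^2}N\geq2Q(z')-\frac{\|w^+\|^2}N\,,\qquad Q(z)\leq2Q(z')+2Q(z'')\,,
\]
and so $(Q-\eta)_+\leq2Q(z'')+\|w^+\|^2/N$. The last inequality of \eqref{eq: K} now gives
\begin{align*}
\A_{K_{1+\epsilon}}\big(J(z,w^+)\big)&\leq-D(z)+\frac\epsilon N\|w_0\|^2-\Big(\frac1k-\frac1N\Big)\sum_{l\geq1}\|w_l\|^2+2\av(Q-\eta)_+\\
&\leq-\Big(\frac\gamma2-2\epsilon C\Big)|z|_2^2-\Big(\frac1k-\frac3N\Big)\sum_{l\geq1}\|w_l\|^2\,.
\end{align*}
Recall that $N>3k$, and choose $\epsilon$ with $2\epsilon C<\min(\gamma/2,\ \delta/\max b_i)$. Then the right hand side is negative for $(z,w^+)\neq0$, so $J$, normalized to have unit length, maps $S(W\oplus T)$ into $\N(K_{1+\epsilon})$. On $S(T)$ we shrink $w_0$ linearly to zero. By \eqref{eq: on T} and the choice of $\epsilon$, the function $\A_{K_{1+\epsilon}}$ stays negative during this homotopy.
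\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: obstruction}]
Take $\epsilon$ as in Lemma \ref{lemma: test}. By Lemma \ref{lemma: no orbits}, for large $L$ Proposition \ref{prop: continuation} applies to the families $\{K_\Lambda\}_{\Lambda\in[1+\epsilon,\Lambda_1]}$ and $\{H_{1-s}\}_{s\in[0,1]}$. The quadratic form
\[
\A_{H_0}(u)=-\sum_{l,i}\Big(\frac\mu{a_i}+\frac lk\Big)\|z_{l,i}\|^2-\sum_l\Big(\frac lk-\frac{\mu-1}N\Big)\|w_l\|^2
\]
is positive definite on the orthogonal complement of $V\oplus T$. Hence orthogonal projection followed by normalization defines a map $\N(H_0)\to S(V\oplus T)$. The required map is the composition
\[
S(W\oplus T)\to\N(K_{1+\epsilon})\to\N(K_{\Lambda_1})\subset\N(H_1)\to\N(H_0)\to S(V\oplus T)\,.
\]
Each arrow is equivariant, and its restriction to $S(T)$ is equivariantly homotopic to the inclusion.

For the second statement we use equivariant Bott periodicity \cite{Atiyah}. Let $U$ be a complex representation of $\Z_k$ and $S^U$ its one-point compactification. Then $\widetilde K_{\Z_k}(S^U)$ is a free module over the representation ring $\Z[x]/(x^k-1)$, generated by the Bott class $\mathrm b_U$. The restriction of $\mathrm b_{U\oplus T}$ to $S^T$ is $\eu(U)\,\mathrm b_T$, where $\eu(\bigoplus_i\C_{l_i})=\prod_i(1-x^{l_i})$. Extend our map radially to $f:S^{W\oplus T}\to S^{V\oplus T}$, and write $f^*\mathrm b_{V\oplus T}=y\,\mathrm b_{W\oplus T}$. Restricting to $S^T$, where $f$ is homotopic to the inclusion, we get $\eu(V)=y\,\eu(W)$. This is \eqref{eq: divisibility}.
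\end{proof}

\section{Contact squeezings induced by $\Z_k$-equivariant maps}\label{sec: local}

Let $d<n$, and write the points of $\C^n$ as $(z,\zeta)\in\C^d\times\C^{n-d}$. The closure of $\wh B^{2n}(R)$ leaves $\wh Z_d(R)$ only along
\[
\Sigma=\{\,\|z\|^2=R\,,\ \zeta=0\,\}\cong S^{2d-1}\times S^1\,.
\]
We will remove this contact by a small displacement in the $\zeta$-direction.

\begin{prop}\label{prop: local}
Suppose that there are distinct numbers $\omega_1,\dots,\omega_m\in(0,1/R)$ and smooth maps $f_1,\dots,f_m:S^{2d-1}\times S^1\to\C^{n-d}$, without common zero, such that
\[
f_l(e^{2\pi it/R}z,\theta+t)=e^{2\pi i\omega_lt}f_l(z,\theta)\qquad\text{for all }t\in\R\,.
\]
Then there is a contact squeezing of $\wh B^{2n}(R)$ into $\wh Z_d(R)$.
\end{prop}

\begin{proof}
Let $h=\eta-\|z\|^2/R$. In $M$ the target is $\{h>0\}$ and the closed ball is $\{h\geq\|\zeta\|^2/R\}$. The flow of $X=X_h$ sends $(z,\zeta,\theta,\eta)$ to $(e^{2\pi it/R}z,\zeta,\theta+t,\eta)$. Extend the $f_l$ to $\{z\neq0\}\subset M$, positively homogeneous of degree one in $z$ and independent of $\zeta$ and $\eta$. Then $Xf_l=2\pi i\omega_lf_l$. Put $f=\sum_lf_l$ and $g=\sum_l\omega_lf_l$, choose $\kappa$ with $\max\omega_l<\kappa<1/R$, and define the homogeneous functions
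\[
G_1=\frac1\pi\Re\langle if,\zeta\rangle\,,\qquad
G_2=\Re\sum_{l\neq l'}\frac{\omega_l(1-\omega_{l'}/\kappa)}{2\pi i(\omega_l-\omega_{l'})}\,\langle f_l,f_{l'}\rangle\,.
\]
The function $G_2$ is chosen so that
\begin{equation}\label{eq: P}
\Re\langle g,f\rangle-\frac{\|g\|^2}\kappa-XG_2=\sum_l\omega_l\Big(1-\frac{\omega_l}\kappa\Big)\|f_l\|^2=:P>0\,.
\end{equation}

Multiply $G_1$ and $G_2$ by the pullback of a compactly supported function on $\{z\neq0\}\subset\R^{2n}\times S^1$ that equals $1$ near $\Sigma$. Let $\Psi_\epsilon$ be the time-1 map of $\epsilon G_1+\epsilon^2G_2$. We work on the slice $\{\eta=1\}$, in a compact neighbourhood $\mathcal O$ of $\Sigma$ near which the cut-off function equals $1$. There the $\zeta$-component of $X_{G_1}$ is $f$ and its other components are $O(\|\zeta\|)$. Using $X_Gh=-XG$ we get
\[
X_{G_1}h=2\Re\langle g,\zeta\rangle\,,\qquad X_{G_1}^2h=2\Re\langle g,f\rangle+O(\|\zeta\|)\,,\qquad X_{G_2}h=-XG_2\,.
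\]
Taylor's formula gives, uniformly on $\mathcal O$,
\[
h\circ\Psi_\epsilon=h+2\epsilon\Re\langle g,\zeta\rangle+\epsilon^2\big(\Re\langle g,f\rangle-XG_2\big)+O\big(\epsilon^2\|\zeta\|+\epsilon^3\big)\,.
\]
On the closed ball we have $h\geq\|\zeta\|^2/R$. Moreover $\kappa\|\zeta\|^2+2\epsilon\Re\langle g,\zeta\rangle\geq-\epsilon^2\|g\|^2/\kappa$. By \eqref{eq: P}, on the part of the closed ball in $\mathcal O$ we thus have
\[
h\circ\Psi_\epsilon\geq\epsilon^2P+\Big(\frac1R-\kappa\Big)\|\zeta\|^2-C\epsilon^2\|\zeta\|-C\epsilon^3\geq\epsilon^2P-C'\epsilon^3
\]
for constants $C,C'$. This is positive for small $\epsilon>0$. On the rest of the closed ball $h$ is bounded below by a positive constant, so $h\circ\Psi_\epsilon>0$ there too for small $\epsilon$.
\end{proof}

\begin{prop}\label{prop: maps give squeezings}
There is a contact squeezing of $\wh B^{2n}(R)$ into $\wh Z_d(R)$, $d<n$, in each of the following cases:
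\begin{itemize}
\item[(i)] $R$ is irrational;
\item[(ii)] $R=k/j$ and there is a $\Z_k$-equivariant map $S(\C_j^d)\to S(U)$, where $U=\bigoplus_{l=1}^{j-1}\C_l^{\,n-d}$.
\end{itemize}
\end{prop}

\begin{proof}
In case (i) the numbers $p/R+q$, with $p\in\Z_{>0}$ and $q\in\Z$, are dense in $\R$. Choose $d$ distinct ones $\omega_l=p_l/R+q_l$ in $(0,1/R)$ and a non-zero vector $v\in\C^{n-d}$. Proposition \ref{prop: local} then applies to $f_l(z,\theta)=z_l^{p_l}e^{2\pi iq_l\theta}v$, for $l=1,\dots,d$.

In case (ii), approximation and averaging give a smooth nowhere vanishing equivariant map $(F_1,\dots,F_{j-1}):S(\C_j^d)\to U$. Put
\[
f_l(z,\theta)=e^{2\pi il\theta/k}\,F_l(e^{-2\pi ij\theta/k}z)\,.
\]
By equivariance $f_l$ is $1$-periodic in $\theta$. Proposition \ref{prop: local} applies with $\omega_l=l/k\in(0,1/R)$.
\end{proof}

\section{Calculations for balls}\label{sec: balls}

We need two facts about equivariant maps. The first is due to Crabb \cite[Theorem 1.3]{Crabb}, building on \cite{Stolz,Meyer}.

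\begin{prop}[Crabb]\label{prop: Crabb}
For every prime power $q$ there is a constant $c_q\geq0$ with the following property. If $l_1,\dots,l_m$ are not divisible by $q$ and $1\leq d\leq\sum_i\gcd(l_i,q)-c_q$, then there is a $\Z_q$-equivariant map $S(\C_1^d)\to S(\bigoplus_i\C_{l_i})$.
\end{prop}

The second is a standard reduction to Sylow subgroups. It is behind the failure of the Borsuk--Ulam theorem for groups whose order is not a prime power (compare \cite{Bartsch92}).

\begin{lemma}\label{lemma: Sylow}
Let $k\geq2$ and $\gcd(j,k)=1$, and let $U$ be a complex representation of $\Z_k$. If for every Sylow subgroup $\Z_q\subset\Z_k$ there is a $\Z_q$-equivariant map $S(\C_j^d)\to S(U)$, then there is a $\Z_k$-equivariant one.
\end{lemma}

\begin{proof}
The action on $S(\C_j^d)$ is free. So the equivariant maps are the sections of a bundle with fibre $S(U)$ over the lens space $Y=S(\C_j^d)/\Z_k$. By hypothesis this bundle has a section over each covering space $Y_q=S(\C_j^d)/\Z_q$. As the fibre is connected, it has a section over the wedge $Y'=\bigvee_qY_q$.

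The map $H_i(Y';\Z)\to H_i(Y;\Z)$ is an isomorphism for $i<2d-1$, since in odd degrees it is $\bigoplus_q\Z_q\cong\Z_k$ and in positive even degrees both groups vanish. It is onto for $i=2d-1$, since the degrees $k/q$ have no common factor. Let $Y''$ be the mapping cylinder of $Y'\to Y$. Then $H^i(Y'',Y';A)=0$ for $i\leq2d-1$ and every abelian group $A$. The fibre is a simple space and the structure group of the bundle is connected, so the obstructions to extending the section have constant coefficients. The section therefore extends over the relative $(2d-1)$-skeleton of $(Y'',Y')$, which contains $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: threshold}]
(i) By Lemma \ref{lemma: coarse} it suffices to exclude contact squeezings, and the case $d=n$ was deduced from Theorem \ref{thm: obstruction} in the introduction. So let $d<n$ and $d>(n-d)\nu(R)$. Then $R=k/j$ is rational. A squeezing maps the closure of $\wh B^{2n}(R)$ into $\wh E(b)$, where $b_1=\dots=b_d=R$ and the other $b_i$ are large, in particular larger than $k$. By \eqref{eq: divisibility},
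\[
\prod_{l=1}^j(1-x^l)^d\quad\text{divides}\quad\prod_{l=1}^{j-1}(1-x^l)^n\qquad\text{in }\Z[x]/(x^k-1)\,.
\]
For $j=1$ we get a contradiction by setting $x=1$. For $j\geq2$, let $q$ be a power of a prime $p$ that attains the minimum in the definition of $\nu(R)$, and evaluate at a primitive $q$-th root of unity $\xi$. For $0<l<q$ the norm of $1-\xi^l$ from $\mathbb Q(\xi)$ to $\mathbb Q$ is $p^{\gcd(l,q)}$. Since $j<q$ and $\gcd(j,q)=1$, comparing norms gives $d\,(\nu(R)+1)\leq n\,\nu(R)$. This contradicts $d>(n-d)\nu(R)$.

(ii) Irrational $R$ are covered by Proposition \ref{prop: maps give squeezings}(i), and for integer $R$ there is nothing to prove. So let $R=k/j$ with $j\geq2$. We construct an equivariant map $S(\C_j^d)\to S(U)$ as required in Proposition \ref{prop: maps give squeezings}(ii). Since $j$ is invertible modulo $k$, for every $l$ a suitable positive power of the coordinate is an equivariant map $\C_j\to\C_l$ that vanishes only at the origin.

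If $d\leq(n-d)(j-1)=\dim_\C U$, we use such powers to send the $d$ coordinates to different summands of $U$, and normalize. This proves the second assertion of (ii), and the first one with $c(R)=0$ when $\nu(R)=j-1$.

In general we apply Lemma \ref{lemma: Sylow}. Let $\Z_q$ be a Sylow subgroup of $\Z_k$, and note that $q\neq j$. If $q<j$, then $\Z_q$ acts trivially on the summand $\C_q$ of $U$, and we can use a constant map. This settles the case $\nu(R)=\infty$, with $c(R)=0$. If $q>j$, then Proposition \ref{prop: Crabb}, combined with a power map $S(\C_j^d)\to S(\C_1^d)$, provides a $\Z_q$-equivariant map as soon as
\[
d\leq(n-d)\sum_{l=1}^{j-1}\gcd(l,q)-c_q\,.
\]
The sum is at least $\nu(R)$, so we can take for $c(R)$ the largest of these constants $c_q$.

Finally, if $k$ is squarefree then $\nu(R)$ is $j-1$ or $\infty$, and if $j\leq2$ then $\nu(R)=j-1$. This gives the last assertion of the theorem.
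\end{proof}

\begin{thebibliography}{99}

\bibitem{Atiyah} M.~F.~Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford \textbf{19} (1968), 113--140.

\bibitem{Bartsch90} T.~Bartsch, \emph{On the genus of representation spheres}, Comment. Math. Helv. \textbf{65} (1990), 85--95.

\bibitem{Bartsch92} T.~Bartsch, \emph{On the existence of Borsuk--Ulam theorems}, Topology \textbf{31} (1992), 533--543.

\bibitem{Chiu} S.-F.~Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. \textbf{166} (2017), 605--655.

\bibitem{CZ} C.~Conley and E.~Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V.~I.~Arnold}, Invent. Math. \textbf{73} (1983), 33--49.

\bibitem{Crabb} M.~C.~Crabb, \emph{A Borsuk--Ulam theorem for cyclic $p$-groups}, arXiv:2211.08087.

\bibitem{EH} I.~Ekeland and H.~Hofer, \emph{Symplectic topology and Hamiltonian dynamics II}, Math. Z. \textbf{203} (1990), 553--567.

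\bibitem{Eli91} Y.~Eliashberg, \emph{New invariants of open symplectic and contact manifolds}, J. Amer. Math. Soc. \textbf{4} (1991), 513--520.

\bibitem{EKP} Y.~Eliashberg, S.~S.~Kim and L.~Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. \textbf{10} (2006), 1635--1747.

\bibitem{Fraser} M.~Fraser, \emph{Contact non-squeezing at large scale in $\R^{2n}\times S^1$}, Internat. J. Math. \textbf{27} (2016); arXiv:1512.08838.

\bibitem{FSZ} M.~Fraser, S.~Sandon and B.~Zhang, \emph{Contact non-squeezing at large scale via generating functions}, arXiv:2310.11993.

\bibitem{Givental} A.~Givental, \emph{Nonlinear generalization of the Maslov index}, in: Theory of singularities and its applications, Adv. Soviet Math. \textbf{1}, Amer. Math. Soc. (1990), 71--103.

\bibitem{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

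\bibitem{LZ} W.~Li and B.~Zhang, \emph{Capacities from the Chiu--Tamarkin complex II: Product formula and toric domains}, arXiv:2611.21220.

\bibitem{Meyer} D.~M.~Meyer, \emph{$\Z/p$-equivariant maps between lens spaces and spheres}, Math. Ann. \textbf{312} (1998), 197--214.

\bibitem{San11} S.~Sandon, \emph{Contact homology, capacity and non-squeezing in $\R^{2n}\times S^1$ via generating functions}, Ann. Inst. Fourier \textbf{61} (2011), 145--185.

\bibitem{Stolz} S.~Stolz, \emph{The level of real projective spaces}, Comment. Math. Helv. \textbf{64} (1989), 661--674.

\bibitem{Ulj} I.~Uljarevi\'c, \emph{A survey on orderability and contact non-squeezing}, arXiv:2504.12061.

\bibitem{Zhang} B.~Zhang, \emph{Capacities from the Chiu--Tamarkin complex}, arXiv:2103.05143.

\end{thebibliography}

\end{document}
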